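\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ii}{\mathrm i}
\newcommand{\jb}[1]{\langle #1\rangle}

\title{\bf Maximum likelihood estimation in Mat\'ern random fields under infill sampling}
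\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The scale, smoothness, range and nugget of a Mat\'ern field are commonly estimated together by maximum likelihood. Under infill sampling, the limiting distribution of this estimator has been available only in special cases, such as known smoothness or a periodic model on a grid. We determine it in every dimension, for fixed and growing domains, with and without measurement error. The sites may be irregular, and the only restriction on their arrangement is an upper bound on the number of close pairs. The analysis rests on a frequency-wise bound with two information scales: the domain volume limits the information at low frequencies, and the number of measurements limits it at high frequencies. We prove that the global maximizer of the likelihood is asymptotically normal and locally asymptotically minimax for all consistently estimable parameters, and that the usual Wald intervals are valid. With $n$ sites in a fixed domain in $\R^d$, the smoothness $\nu$ is estimated at rate $n^{-1/2}$ from exact data and at rate $n^{-d/(4\nu+2d)}$ from noisy data. For noisy data in a fixed domain of dimension at most three, we also compute the limiting covariance.
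\end{abstract}

\section{Introduction}

What can be learned about the covariance of a Gaussian random field depends on where new observations are placed. Sites added in a growing region supply nearly independent replicates. Sites added between existing ones only show finer detail of the same realization, so some parameters are learned with increasing precision while others may not be learned at all. In geostatistics and computer experiments, the Mat\'ern model is nevertheless fitted by maximizing the likelihood over all its parameters, and standard errors are taken from the inverse Fisher information. This leads to the following question: {\it Is the joint maximum likelihood estimator of the Mat\'ern parameters asymptotically normal and efficient under infill sampling, and at what rates?} The question goes back to Stein (1999, Chapter~6), who used a periodic analogue of the model to indicate what should be expected. Bachoc (2021) and Porcu et al.\ (2024) survey the later work.

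When the smoothness is known and there is no measurement error, the answer is well established. Ying (1991) treated the Ornstein--Uhlenbeck process. For a fixed domain in dimension $d\le3$, Zhang (2004) showed that only one combination of variance and range, the microergodic parameter, can be estimated consistently. Asymptotic normality of its likelihood estimator was proved by Du et al.\ (2009), Wang and Loh (2011) and Kaufman and Shaby (2013). Separation of variance and range in higher dimensions was studied by Anderes (2010) and Bolin and Kirchner (2023). For increasing domains without infill, see Mardia and Marshall (1984) and Bachoc (2014).

Measurement error and unknown smoothness each add a difficulty. With measurement error, Chen et al.\ (2000) and Chang et al.\ (2017) obtained limit laws for the Ornstein--Uhlenbeck process. Tang et al.\ (2021) treated general known smoothness under assumptions on the eigenvalues of the covariance matrix, which they examined numerically. With unknown smoothness, Karvonen (2023) and Korte-Stapff et al.\ (2025) proved asymptotic bounds and consistency for exact data, and Petit (2022) proved asymptotic normality for a periodic model on the circle. Quadratic-variation estimators were constructed by Loh et al.\ (2021) and Loh and Sun (2023), and posterior contraction was studied by Li et al.\ (2024). For fractional Brownian motion on a one-dimensional grid, optimal rates and efficiency bounds are due to Gloter and Hoffmann (2007), Brouste and Fukasawa (2018) and Szymanski and Takabatake (2023).

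To our knowledge, no limit law is available for the joint estimator at irregular sites in $\R^d$. The covariance matrix then has no Markov or Toeplitz structure. Moreover, matrices with different smoothness are not uniformly comparable, and the parameters are estimated at different rates.

At sites $S_1,\dots,S_n\in\R^d$ we observe
\begin{equation}\label{model}
Y_i=z_i^\top\beta+X(S_i)+\varepsilon_i,\qquad 1\le i\le n.
\end{equation}
The regressors $z_i\in\R^k$ are known and $k\ge0$ is fixed. The errors are i.i.d.\ $\cN(0,\tau)$ and independent of $X$. The centered Gaussian field $X$ has covariance $\int e^{\ii\omega^\top(s-t)}f_\theta(\omega)\,d\omega$, where
\begin{equation}\label{matern}
f_\theta(\omega)=e^{\varphi}(\kappa+|\omega|^2)^{-\nu-d/2},\qquad \theta=(\varphi,\nu,\kappa,\tau).
\end{equation}
Thus $\nu$ is the smoothness, $\kappa^{-1/2}$ is the range and $\tau$ is the nugget. Up to a factor depending only on $\nu$ and $d$, $e^\varphi$ is the microergodic parameter.

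Our main contribution is an affirmative answer to the question above. Two information scales also appear in Dette and Hu (2026), who study the mean of spatial functional data. They separate an observation-level error, which depends on the number of measurements, from the error caused by the latent field, which under infill depends only on the domain volume. Balancing the two locates a phase transition. A similar separation holds for the covariance, one frequency at a time. For a domain of volume $V$, we show that the weight of frequency $\omega$ in the likelihood is at most a constant times
\[
\min\{V,\;nf_\theta(\omega)/\tau\}.
\]
The two terms balance at a transition frequency, which determines the rates for scale, smoothness and range. The volume bound also lets us construct many contrasts concentrated in any frequency band below the transition. These contrasts give matching lower bounds on the information.

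Several tools come from elsewhere. The weight just mentioned is the leverage function of the random-features literature, and bounding it with a windowed exponential follows Avron et al.\ (2017). The triangular normalization of scale and smoothness appears in Brouste and Fukasawa (2018) and Petit (2022). We localize the estimator by the likelihood-ratio method of Ibragimov and Has'minskii (1981). All proofs are given in the supplementary materials.

\section{Statistical framework and methodology}

The sites and regressors in \eqref{model} are deterministic and may change with $n$.

\begin{assumption}[Infill design]\label{a1}
The sites lie in $[0,L_n)^d$ with $L_n\ge1$. With $V_n=L_n^d$, the average spacing $\delta_n=(V_n/n)^{1/d}$ tends to zero. Either $V_n$ is bounded or $V_n\to\infty$.
\end{assumption}

\begin{assumption}[Bounded clustering]\label{a2}
There is a constant $C_D$ such that, for all $n$ and $r>0$,
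\[
\#\{(i,i'):i\ne i',\ |S_i-S_{i'}|\le r\}\le C_D\,n\,(r/\delta_n)^d .
\]
\end{assumption}

Assumption~\ref{a2} bounds the empirical $K$-function of the sites by a multiple of that of a Poisson pattern. By a packing argument, it holds if the sites are at least $c\delta_n$ apart, which covers grids and quasi-uniform designs. Holes in the design are allowed. If the $S_i/L_n$ are i.i.d.\ with a bounded density, the assumption holds with $C_D=O_p(1)$; see Lemma~\ref{iid}. Our limit theorems hold along every sequence of designs with a given $C_D$, hence uniformly over such designs. The convergence in distribution and in probability below therefore extends to random sites drawn independently of $X$ and the errors.

\begin{assumption}[Parameter set]\label{a3}
The set $\Theta\subset\R\times(0,\infty)^2\times[0,\infty)$ is a product of compact intervals, and the first is nondegenerate. The last is either $\{0\}$ (the {\it exact model}) or a subset of $(0,\infty)$ (the {\it noisy model}).
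\end{assumption}

A one-point interval represents a known parameter. The other coordinates are called {\it free}.

\subsection{Likelihood estimator}

Let $\cA=\{a\in\R^n:\sum_ia_iz_i=0\}$, let the columns of $U$ be an orthonormal basis of $\cA$, and let $K_\theta$ be the covariance matrix of $U^\top Y$. We consider any measurable choice of
\begin{equation}\label{mle}
\hat\theta\in\operatorname*{arg\,min}_{\theta\in\Theta}\ \{\log\det K_\theta+Y^\top UK_\theta^{-1}U^\top Y\}.
\end{equation}
For $k=0$ this is the maximum likelihood estimator, and for $k\ge1$ it is the restricted maximum likelihood estimator.

\subsection{Information scales}

Let $\theta_0=(\varphi_0,\nu_0,\kappa_0,\tau_0)\in\Theta$ be the true parameter. Define the transition frequency $\Omega_n$ and two effective sample sizes by
\begin{equation}\label{scales}
\Omega_n=\begin{cases}\delta_n^{-1},&\text{exact model},\\ \delta_n^{-d/(2\nu_0+d)},&\text{noisy model},\end{cases}
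\quad N_n=V_n\Omega_n^d,\quad
J_n=\begin{cases}V_n,&d\le3,\\ V_n\log\Omega_n,&d=4,\\ V_n\Omega_n^{d-4},&d\ge5.\end{cases}
\end{equation}
In the exact model $N_n=n$. In the noisy model $N_n=n^{d/(2\nu_0+d)}V_n^{2\nu_0/(2\nu_0+d)}=o(n)$. Writing $\Delta\varphi=\varphi-\varphi_0$, and similarly for the other coordinates, we introduce the local parameter
\begin{equation}\label{local}
u(\theta)=\bigl(\sqrt{N_n}(\Delta\varphi-2\Delta\nu\log\Omega_n),\ \sqrt{N_n}\,\Delta\nu,\ \sqrt{J_n}\,\Delta\kappa,\ \sqrt n\,\Delta\tau\bigr).
\end{equation}

The sequence $J_n$ is bounded exactly when $d\le3$ and $V_n$ is bounded. In this case $\kappa$ has no consistent estimator (Zhang, 2004). Let $\cR$ be the set of free coordinates, with $\kappa$ removed if $J_n$ is bounded. The minimization in \eqref{mle} still includes $\kappa$. The Fisher information for the coordinates in $\cR$ is
\[
\cI_n(\theta)=\Bigl(\tfrac12\tr\{K_\theta^{-1}(\partial_jK_\theta)K_\theta^{-1}(\partial_lK_\theta)\}\Bigr)_{j,l\in\cR}.
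\]
Define $D_n$ by $u(\theta)_\cR=D_n(\theta-\theta_0)_\cR$, and put $\Gamma_n=D_n^{-\top}\cI_n(\theta_0)D_n^{-1}$.

\section{Theoretical guarantees}

We first give the limit law and the rates, then prove efficiency, and finally compute the limiting variance for noisy data. The true parameter may depend on $n$, subject to one condition.

\begin{assumption}[Interior parameter]\label{a4}
The coordinates of $\theta_0$ in $\cR$ are bounded away from the endpoints of their intervals.
\end{assumption}

\subsection{Asymptotic normality}

\begin{theorem}\label{main}
Suppose that Assumptions \ref{a1}--\ref{a3} and \ref{a4} hold. There are constants $c,C,\eta>0$ such that, for all large $n$, the eigenvalues of $\Gamma_n$ lie in $[c,C]$ and
\begin{equation}\label{tail}
\PP_{\theta_0}\{|u(\hat\theta)|\ge R\}\le Ce^{-cR^2}+Ce^{-cn^\eta},\qquad R>0.
\end{equation}
Moreover,
\begin{equation}\label{clt}
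\cI_n(\theta_0)^{1/2}(\hat\theta-\theta_0)_\cR\longrightarrow\cN(0,\Id)
\end{equation}
in distribution and with all moments, and $\cI_n(\theta_0)^{-1/2}\cI_n(\hat\theta)\cI_n(\theta_0)^{-1/2}\to\Id$ in probability.
\end{theorem}

The last assertion shows that Wald intervals and ellipsoids computed from $\cI_n(\hat\theta)$ have the nominal asymptotic coverage. This remains true when the range estimate inserted in $\cI_n$ is inconsistent.

\begin{corollary}[Rates]\label{rates}
Under the conditions of Theorem~\ref{main}, the following hold for the coordinates in $\cR$:
\[
\E(\hat\nu-\nu_0)^2\asymp N_n^{-1},\qquad \E(\hat\kappa-\kappa_0)^2\asymp J_n^{-1},\qquad
\sqrt n\,(\hat\tau/\tau_0-1)\longrightarrow\cN(0,2).
\]
In addition, $\E(\hat\varphi-\varphi_0)^2$ is of order $N_n^{-1}\log^2(1/\delta_n)$ if $\nu$ is free and of order $N_n^{-1}$ if $\nu$ is known.
\end{corollary}

For $d\le3$ the corollary displays both information scales. The nugget is learned from the $n$ measurements, whereas the range is learned from the volume $V_n$, however densely the domain is sampled. With noisy data, scale and smoothness depend on a weighted geometric mean of $n$ and $V_n$. From dimension four on, infill also improves the rate for the range.

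\subsection{Efficiency}

The next result shows that neither the rates nor the constants can be improved.

\begin{theorem}[Local asymptotic minimaxity]\label{eff}
Suppose that the conditions of Theorem~\ref{main} hold. Let $b_n\in\R^\cR\setminus\{0\}$ and $\sigma_n^2=b_n^\top\cI_n(\theta_0)^{-1}b_n$. For an estimator $\tilde t$ based on $U^\top Y$, put
\[
\mathcal L_n(\tilde t,R)=\sup_{\theta\in\Theta:\,|u(\theta)|\le R}\sigma_n^{-2}\,\E_\theta(\tilde t-b_n^\top\theta_\cR)^2 .
\]
Then $\lim_{R\to\infty}\liminf_n\inf_{\tilde t}\mathcal L_n(\tilde t,R)\ge1$, and $\mathcal L_n(b_n^\top\hat\theta_\cR,R)\to1$ for every $R>0$.
\end{theorem}

\subsection{Limiting variance for noisy data}

For exact data, $\Gamma_n$ depends on the arrangement of neighboring sites. For noisy data, the transition wavelength $\Omega_n^{-1}$ is much longer than the spacing, and only the density of the sites matters. Let $L_n=1$, let $p$ be a bounded probability density on $[0,1]^d$, and put $\hat p(\omega)=\int e^{\ii\omega^\top x}p(x)\,dx$ and $\hat p_n(\omega)=n^{-1}\sum_ie^{\ii\omega^\top S_i}$. We require
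\begin{equation}\label{equi}
\int_{|\omega|\le M\Omega_n}|\hat p_n(\omega)-\hat p(\omega)|^2\,d\omega\to0\qquad\text{for every }M>0 .
\end{equation}
For i.i.d.\ sites with density $p$, the integral has expectation $O(N_n/n)\to0$. For the midpoint grid and $p=1$, \eqref{equi} follows from $\hat p(\omega)=\hat p_n(\omega)\prod_{j}\{\sin(\delta_n\omega_j/2)/(\delta_n\omega_j/2)\}$ and $\delta_n\Omega_n\to0$.

\begin{theorem}[Explicit limit]\label{explicit}
Consider the noisy model with $d\le3$, $L_n=1$ and fixed $\theta_0$. Assume the conditions of Theorem~\ref{main} and \eqref{equi}. Put $v(\xi)=(1,-2\log|\xi|)^\top$ and
\[
\Gamma=\frac1{2(2\pi)^d}\int_{[0,1]^d}\int_{\R^d}
\left\{\frac{(2\pi)^de^{\varphi_0}p(x)}{(2\pi)^de^{\varphi_0}p(x)+\tau_0|\xi|^{2\nu_0+d}}\right\}^2v(\xi)v(\xi)^\top d\xi\,dx .
\]
If $\nu$ is free, then
\[
n^{d/(4\nu_0+2d)}\Bigl(\hat\varphi-\varphi_0-\frac{2\log n}{2\nu_0+d}(\hat\nu-\nu_0),\ \hat\nu-\nu_0\Bigr)\longrightarrow\cN(0,\Gamma^{-1}).
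\]
If $\nu$ is known, then $n^{d/(4\nu_0+2d)}(\hat\varphi-\varphi_0)\to\cN(0,1/\Gamma_{11})$.
\end{theorem}

\begin{remark}
Let $\alpha=d/(2\nu_0+d)$ and let $v_d$ be the volume of the unit ball. Polar coordinates and the beta integral give
\[
\Gamma_{11}=\frac{v_d\,\pi\alpha(1-\alpha)}{2(2\pi)^d\sin(\pi\alpha)}\int\{(2\pi)^de^{\varphi_0}p(x)/\tau_0\}^{\alpha}dx .
\]
For known $\nu$, we thus obtain the rate of Tang et al.\ (2021) without eigenvalue assumptions and with an explicit constant. For $d=1$, $\nu_0=1/2$ and $p=1$, the estimator of the microergodic parameter $\vartheta=\pi e^{\varphi_0}$ has asymptotic variance $4\sqrt{2\tau_0}\,\vartheta^{3/2}n^{-1/2}$, in agreement with Chen et al.\ (2000).
\end{remark}

\section{Concluding remarks}

We have shown that standard likelihood inference for the Mat\'ern model is valid and efficient under infill sampling, with unknown smoothness, irregular sites and measurement error. The rates follow from the frequency at which the domain volume and the number of measurements impose the same limit on the information.

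The results are asymptotic, and we have not studied finite-sample accuracy. They assume a correctly specified isotropic Gaussian model and a compact parameter set. A nugget that tends to zero, anisotropy and approximate likelihoods are not covered.

\section*{Declaration of AI use}
This paper, including its proofs, was written by an AI system.

\section*{References}
{\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt\parsep=1pt}
\item Anderes, E. (2010). On the consistent separation of scale and variance for Gaussian random fields. {\it Ann. Statist.} 38.
\item Avron, H., Kapralov, M., Musco, C., Musco, C., Velingker, A. and Zandieh, A. (2017). Random Fourier features for kernel ridge regression: approximation bounds and statistical guarantees. {\it ICML}.
\item Bachoc, F. (2014). Asymptotic analysis of the role of spatial sampling for covariance parameter estimation of Gaussian processes. {\it J. Multivariate Anal.} 125.
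\item Bachoc, F. (2021). Asymptotic analysis of maximum likelihood estimation of covariance parameters for Gaussian processes: an introduction with proofs. In {\it Advances in Contemporary Statistics and Econometrics}. Springer.
\item Berezin, F. A. (1972). Covariant and contravariant symbols of operators. {\it Math. USSR Izv.} 6.
\item Bolin, D. and Kirchner, K. (2023). Equivalence of measures and asymptotically optimal linear prediction for Gaussian random fields with fractional-order covariance operators. {\it Bernoulli} 29.
\item Brouste, A. and Fukasawa, M. (2018). Local asymptotic normality property for fractional Gaussian noise under high-frequency observations. {\it Ann. Statist.} 46.
\item Chang, C.-H., Huang, H.-C. and Ing, C.-K. (2017). Mixed domain asymptotics for a stochastic process model with time trend and measurement error. {\it Bernoulli} 23.
\item Chen, H.-S., Simpson, D. G. and Ying, Z. (2000). Infill asymptotics for a stochastic process model with measurement error. {\it Statist. Sinica} 10.
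\item Dette, H. and Hu, Q. (2026). Mean estimation in spatial functional data. arXiv:2610.31949.
\item Du, J., Zhang, H. and Mandrekar, V. S. (2009). Fixed-domain asymptotic properties of tapered maximum likelihood estimators. {\it Ann. Statist.} 37.
\item Gill, R. D. and Levit, B. Y. (1995). Applications of the van Trees inequality: a Bayesian Cram\'er--Rao bound. {\it Bernoulli} 1.
\item Gloter, A. and Hoffmann, M. (2007). Estimation of the Hurst parameter from discrete noisy data. {\it Ann. Statist.} 35.
\item Ibragimov, I. A. and Has'minskii, R. Z. (1981). {\it Statistical Estimation: Asymptotic Theory}. Springer.
\item Karvonen, T. (2023). Asymptotic bounds for smoothness parameter estimates in Gaussian process interpolation. {\it SIAM/ASA J. Uncertain. Quantif.} 11.
\item Kaufman, C. G. and Shaby, B. A. (2013). The role of the range parameter for estimation and prediction in geostatistics. {\it Biometrika} 100.
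\item Korte-Stapff, M., Karvonen, T. and Moulines, E. (2025). Smoothness estimation for Whittle--Mat\'ern processes on closed Riemannian manifolds. {\it Stochastic Process. Appl.}
\item Li, C., Sun, S. and Zhu, Y. (2024). Fixed-domain posterior contraction rates for spatial Gaussian process model with nugget. {\it J. Amer. Statist. Assoc.} 119.
\item Loh, W.-L. and Sun, S. (2023). Estimating the parameters of some common Gaussian random fields with nugget under fixed-domain asymptotics. {\it Bernoulli} 29.
\item Loh, W.-L., Sun, S. and Wen, J. (2021). On fixed-domain asymptotics, parameter estimation and isotropic Gaussian random fields with Mat\'ern covariance functions. {\it Ann. Statist.} 49.
\item Mardia, K. V. and Marshall, R. J. (1984). Maximum likelihood estimation of models for residual covariance in spatial regression. {\it Biometrika} 71.
\item Petit, S. (2022). An asymptotic study of the joint maximum likelihood estimation of the regularity and the amplitude parameters of a periodized Mat\'ern model. arXiv preprint.
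\item Porcu, E., Bevilacqua, M., Schaback, R. and Oates, C. J. (2024). The Mat\'ern model: a journey through statistics, numerical analysis and machine learning. {\it Statist. Sci.} 39.
\item Stein, M. L. (1999). {\it Interpolation of Spatial Data}. Springer.
\item Szymanski, G. and Takabatake, T. (2023). Asymptotic efficiency for fractional Brownian motion with general noise. arXiv preprint.
\item Tang, W., Zhang, L. and Banerjee, S. (2021). On identifiability and consistency of the nugget in Gaussian spatial process models. {\it J. R. Stat. Soc. B} 83.
\item Wang, D. and Loh, W.-L. (2011). On fixed-domain asymptotics and covariance tapering in Gaussian random field models. {\it Electron. J. Stat.} 5.
\item Ying, Z. (1991). Asymptotic properties of a maximum likelihood estimator with data from a Gaussian process. {\it J. Multivariate Anal.} 36.
\item Zhang, H. (2004). Inconsistent estimation and asymptotically equal interpolations in model-based geostatistics. {\it J. Amer. Statist. Assoc.} 99.
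\end{list}}

\clearpage
\setcounter{section}{0}
\renewcommand{\thesection}{S.\arabic{section}}
\section*{Supplementary materials}

\section{Technical lemmas}

Except in Lemma~\ref{iid}, the conditions of Theorem~\ref{main} are in force and $n$ is large. We drop the index $n$ from $L,V,\delta,\Omega,N,J$. The quantities \eqref{scales} with $\nu$ in place of $\nu_0$ are denoted by $\Omega_\theta,N_\theta,J_\theta$. Put $\jb\omega=(1+|\omega|^2)^{1/2}$.

Enlarge each free interval of $\Theta$ slightly, obtaining a set $\Theta'$ that still satisfies Assumption~\ref{a3}. Let $[\nu_-,\nu_+]$ be its interval for $\nu$. We regard $\cU=u(\Theta)$ and $\cU'=u(\Theta')$ as subsets of the space of free coordinates, and we identify $\theta$ with $u=u(\theta)$. On $\cU'$ we have $|u|\le Cn$. The inverse of \eqref{local} has bounded derivative, so for some fixed $r_0>0$ every ball of radius $r_0$ centered in $\cU$ lies in $\cU'$.

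We call $\theta\in\Theta'$ {\it near} if $|\Delta\nu|\log(1/\delta)\le1$, and {\it far} otherwise. For near $\theta$,
\begin{equation}\label{near}
\Omega_\theta\asymp\Omega,\qquad N_\theta\asymp N,\qquad J_\theta\asymp J,\qquad |u_1|\le C\sqrt N .
\end{equation}
A bounded sequence of local parameters is eventually near.

For $a\in\mathbb C^n$ put $\hat a(\omega)=\sum_ia_ie^{\ii\omega^\top S_i}$ and
\[
q_\theta(a)=\int|\hat a|^2f_\theta\,d\omega+\tau|a|^2 .
\]
For real $a$ this is the variance of $a^\top Y$. The form is positive definite because the sites are distinct by Assumption~\ref{a2}. In the noisy model we adjoin a point $*$ to $\R^d$ and set $f_\theta(*)=\tau$. Let $\mu_{a,\theta}$ be the measure with density $|\hat a|^2f_\theta$ on $\R^d$ and mass $\tau|a|^2$ at $*$.

For a subspace $E\subset\R^n$ with $q_\theta$-orthonormal basis $(a_i)$, define the {\it leverage measure}
\[
\Lambda_{\theta,E}=\sum_i\mu_{a_i,\theta},\qquad \Lambda_\theta=\Lambda_{\theta,\cA}.
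\]
The number $\Lambda_{\theta,E}(B)$ is the trace of the form $a\mapsto\mu_{a,\theta}(B)$ relative to $q_\theta$ on $E$. Hence the measure does not depend on the basis, increases with $E$, and has total mass $\dim E$.

For a real function $g$, let $T_\theta[g]$ be the symmetric matrix of the form $a\mapsto\int g\,d\mu_{a,\theta}$ in a fixed $q_\theta$-orthonormal basis of $\cA$. Its eigenvalues are averages of $g$ under probability measures that sum to $\Lambda_\theta$. Jensen's inequality therefore gives the inequality of Berezin (1972) for the Schatten norms,
\begin{equation}\label{ber}
\|T_\theta[g]\|_p\le\|g\|_{L^p(\Lambda_\theta)},\qquad 1\le p\le\infty .
\end{equation}
We abbreviate $T[g]=T_{\theta_0}[g]$ and $\|g\|_p=\|g\|_{L^p(\Lambda_{\theta_0})}$.

\begin{lemma}[Two information scales]\label{lev}
Let $\gamma=\min(1/2,\nu_-)$ and $w_\theta(\omega)=\log\{\Omega_\theta^2/(\kappa+|\omega|^2)\}$. For all $\theta\in\Theta'$ and all subspaces $E$:
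\begin{itemize}
\item[(i)] the density of $\Lambda_{\theta,E}$ on $\R^d$ is at most $CV$;
\item[(ii)] $\Lambda_{\theta,E}\{\omega\in\R^d:|\omega|>x\Omega_\theta\}\le CN_\theta x^{-\gamma}$ for $x\ge1$;
\item[(iii)] $\int_{\R^d}e^{\gamma|w_\theta|/4}d\Lambda_{\theta,E}\le CN_\theta$ and $\int_{\R^d}\jb\omega^{-4}d\Lambda_{\theta,E}\le CJ_\theta$.
\end{itemize}
Part (i) also holds for $\tau=0$ and the spectral density $\jb\omega^{-2m}$, for any fixed $m>d/2$.
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality, the density at $\omega$ equals
\begin{equation}\label{var}
f_\theta(\omega)\max_{0\ne a\in E+\ii E}|\hat a(\omega)|^2/q_\theta(a).
\end{equation}
Choose a Schwartz function $h$ with $\int e^{\ii\xi^\top x}h(\xi)\,d\xi=1$ for $x\in[0,1]^d$. Then $\hat a(\omega)=V\int\hat a(\omega+\xi)h(L\xi)\,d\xi$. Since $L\ge1$, we have $f_\theta(\omega)/f_\theta(\omega+\xi)\le C\jb{L\xi}^{2\nu+d}$. Thus
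\[
f_\theta(\omega)|\hat a(\omega)|^2\le Cq_\theta(a)V^2\int|h(L\xi)|^2\jb{L\xi}^{2\nu+d}d\xi\le CVq_\theta(a).
\]
This proves (i) and the final assertion.

For (ii) we may take $E=\R^n$. In the noisy model, $|\hat a|^2\le n|a|^2\le nq_\theta(a)/\tau$, so \eqref{var} is at most $nf_\theta(\omega)/\tau$. Since $n=V\Omega_\theta^{2\nu+d}$, integration gives the bound $CN_\theta x^{-2\nu}$.

In the exact model, put $r=\delta x^{-1/2}\le1$. Let $E'$ consist of the vectors supported on sites that have no other site within distance $r$. By Assumption~\ref{a2}, the codimension of $E'$ is at most $C_Dnx^{-d/2}$. Take a nonzero smooth function $\chi$ supported in the ball of radius $1/2$, with Fourier transform $\hat\chi$. For $a\in E'$, the terms of $\sum_ia_i\chi((\cdot-S_i)/r)$ have disjoint supports, so Plancherel's identity gives
\[
|a|^2=Cr^d\int|\hat a(\omega)|^2|\hat\chi(r\omega)|^2d\omega\le Cr^{-2\nu}q_\theta(a).
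\]
Here we used $|\hat\chi(r\omega)|^2\le C\jb{r\omega}^{-2\nu-d}\le Cr^{-2\nu-d}f_\theta(\omega)$. By \eqref{var}, $\Lambda_{\theta,E'}$ has density at most $Cnr^{-2\nu}f_\theta$, and so it gives mass at most $Cnx^{-\nu}$ to $\{|\omega|>x/\delta\}$. Passing from $E'$ to $\R^n$ adds total mass equal to the codimension. This proves (ii).

For (iii), note that $e^{|w_\theta|/2}\asymp\max(\Omega_\theta/\jb\omega,\jb\omega/\Omega_\theta)$. Apply (i) on $\{|\omega|\le\Omega_\theta\}$ and (ii) on the dyadic shells outside this ball.
\end{proof}

Put $m_-=(d+\nu_-)/2$, $m_+=\nu_++d/2+1$ and $H_m(a)=\int|\hat a|^2\jb\omega^{-2m}d\omega$.

\begin{lemma}[Contrasts in a frequency band]\label{band}
There is a constant $\rho_0\ge1$ with the following property. For every $\rho\in[\rho_0,1/\delta]$, there are a subspace $E_\rho\subset\cA$ with $\dim E_\rho\ge cV\rho^d$ and a norm $|\cdot|_\rho$ on it such that, uniformly in $a\in E_\rho$ and $m\in[m_-,m_+]$,
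\[
H_m(a)\asymp\rho^{d-2m}|a|_\rho^2,\qquad |a|^2\le C(\rho\delta)^d|a|_\rho^2 .
\]
\end{lemma}

\begin{proof}
Cover $[0,L)^d$ by $M=\lceil L\rho\rceil^d\asymp V\rho^d$ grid cubes $Q$ of side $1/\rho$. Let $n_Q$ be the number of sites in $Q$, and put $\bar n=n/M\asymp(\rho\delta)^{-d}$. Assumption~\ref{a2} and $\rho\delta\le1$ give $\sum_Qn_Q^2\le Cn\bar n$. The cubes with $n_Q\ge\bar n/2$ contain at least $n/2$ sites, so by Cauchy--Schwarz there are at least $cM$ of them. Among these we keep the cubes in the largest residue class of the grid index modulo $2$. Their concentric open doubles are disjoint.

Let $E^0$ consist of the vectors that equal $c_Q/n_Q$ at the sites of each retained cube $Q$, for some $c_Q\in\R$, and vanish elsewhere. Put $|a|_\rho^2=\sum_Qc_Q^2$. Then $\dim E^0\ge cV\rho^d$ and $|a|^2\le2|a|_\rho^2/\bar n$.

For the lower bound on $H_m$, let $\chi_Q$ be rescaled translates of one smooth function, equal to $1$ on $Q$ and supported in its open double. Put $g=\sum_Qc_Q\chi_Q$, so that $\sum_ia_ig(S_i)=|a|_\rho^2$. Fix an integer $l\ge m_+$. Disjointness of the supports gives
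\[
\int|\hat g|^2\jb\omega^{2m}d\omega\le\rho^{2m}\int|\hat g|^2\jb{\omega/\rho}^{2l}d\omega\le C\rho^{2m-d}|a|_\rho^2 .
\]
Fourier inversion and Cauchy--Schwarz yield $|a|_\rho^4\le CH_m(a)\rho^{2m-d}|a|_\rho^2$, which is the lower bound.

For the upper bound, the Mat\'ern covariance $\Phi(x)=\int e^{\ii\omega^\top x}\jb\omega^{-2m_-}d\omega$ satisfies $|\Phi(x)|\le Ce^{-|x|/2}$. Hence, for $a\in E^0$,
\[
\int|\hat a|^2\jb{\omega/\rho}^{-2m_-}d\omega
\le C\rho^d\sum_{Q,Q'}|c_Qc_{Q'}|e^{-\rho\operatorname{dist}(Q,Q')/2}\le C\rho^d|a|_\rho^2 .
\]
It follows that, for $0<\epsilon\le1$ and $m\in[m_-,m_+]$,
\begin{equation}\label{high}
\int_{|\omega|>\epsilon\rho}|\hat a|^2\jb\omega^{-2m}d\omega\le C_\epsilon\rho^{d-2m}|a|_\rho^2 .
\end{equation}

It remains to control the low frequencies. By Lemma~\ref{lev}(i), the form $\int_{|\omega|\le\epsilon\rho}|\hat a|^2\jb\omega^{-2m_+}d\omega$ has trace at most $CV(\epsilon\rho)^d$ relative to $H_{m_+}$ on $E^0$. For a small fixed $\epsilon$, at most $\dim E^0/4$ of its eigenvalues exceed $1/2$. Let $E_\rho$ be the intersection of $\cA$ with the span of the remaining eigenvectors. For large $\rho_0$ we have $k\le\dim E^0/4$, so $\dim E_\rho\ge\dim E^0/2$.

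On $E_\rho$, \eqref{high} gives $H_{m_+}(a)\le2C_\epsilon\rho^{d-2m_+}|a|_\rho^2$. For general $m$, the part of $H_m(a)$ from $|\omega|\le\rho$ is at most $(2\rho^2)^{m_+-m}H_{m_+}(a)$, and \eqref{high} bounds the rest.
\end{proof}

Let $r_u=f_\theta/f_{\theta_0}$ and $g_j(u)=\partial\log f_\theta/\partial u_j$. On $\R^d$,
\[
g_1(u)=N^{-1/2},\qquad g_2(u)=N^{-1/2}\log\frac{\Omega^2}{\kappa+|\omega|^2},\qquad g_3(u)=-J^{-1/2}\frac{\nu+d/2}{\kappa+|\omega|^2}.
\]
These three functions vanish at $*$. In the noisy model, $g_4(u)=n^{-1/2}\tau^{-1}1_{\{*\}}$.

Put $T_u=T[r_u]$ and $G_j=T[g_j(0)]$. For the $q_{\theta_0}$-orthonormal basis $(a_i)$ of $\cA$, the vector $\zeta=(a_i^\top Y)$ has law $\cN(0,T_u)$ under $\theta$, and $T_0=\Id$. The likelihood ratio $Z(u)$ of $\theta$ to $\theta_0$ and the score $\dot\ell(u)=\nabla\log Z(u)$ satisfy
\begin{equation}\label{lr}
2\log Z(u)=\zeta^\top(\Id-T_u^{-1})\zeta-\log\det T_u,\qquad 2\dot\ell_j(0)=\zeta^\top G_j\zeta-\tr G_j .
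\end{equation}
In particular, $(\Gamma_n)_{jl}=\frac12\tr(G_jG_l)$. Let $u^\circ$ be $u$ with its coordinates in $\cR$ set to zero. Thus $u^\circ=0$ unless $J$ is bounded.

\begin{lemma}\label{symb}
(i) The norm of $g_j(u)$ in $L^2(\Lambda_\theta)$ is at most $C$ for near $\theta$ and at most $Cn$ for all $\theta\in\Theta'$.

(ii) For near $\theta$, $\|(r_u-1)1_{\R^d}\|_2\le C(|u_1|+|u_2|+|u_3|)$.

(iii) For every bounded sequence $u\in\cU$ and every $j\in\cR$,
\[
\Bigl\|r_u-r_{u^\circ}-\sum_{l\in\cR}u_lg_l(0)\Bigr\|_2\to0,\qquad \|g_j(u)\|_4\to0,\qquad \|r_ug_j(u)-g_j(0)\|_2\to0 .
\]
\end{lemma}

\begin{proof}
Part (i) follows from Lemma~\ref{lev}(iii). We use \eqref{near} in the near case, and $N_\theta\le n$ and $|\log(\Omega/\Omega_\theta)|\le\log n$ in general.

On $\R^d$ write $r_u=e^x(1+y)$, where
\[
x=N^{-1/2}(u_1+u_2w_{\theta_0}),\qquad 1+y=\Bigl(\frac{\kappa_0+|\omega|^2}{\kappa+|\omega|^2}\Bigr)^{\nu+d/2}.
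\]
We extend $x$ and $y$ by zero at $*$. We have $|y|\le C|\Delta\kappa|\jb\omega^{-2}\le C$, and hence $\|y\|_2\le C|u_3|$. For near $\theta$, $e^{|x|}\le Ce^{|w_{\theta_0}|/\log(1/\delta)}$. With $t=|u_1|+|u_2|$, Lemma~\ref{lev}(iii) therefore gives
\[
\|e^x-1\|_2\le Ct,\qquad \|e^x-1\|_4\le CtN^{-1/4},\qquad \|e^x-1-x\|_2\le Ct^2N^{-1/2}.
\]
Since $r_u-1=(e^x-1)(1+y)+y$ on $\R^d$, part (ii) follows.

Now let $u$ be bounded, so that $\|y\|_4$ and $\|r_u-1\|_4$ are bounded. Let $y_0$ be $y$ with $\nu_0$ in place of $\nu$. Then $\|y-y_0\|_2\le C|\Delta\nu||u_3|\to0$. By H\"older's inequality, each term on the right of
\[
e^x(1+y)-1-x-y_0=(e^x-1-x)+(e^x-1)y+(y-y_0)
\]
tends to zero in $L^2$. If $J$ is bounded, then $r_{u^\circ}=1+y_0$. If $J\to\infty$, then $r_{u^\circ}=1$, and Taylor's formula gives $\|y_0-u_3g_3(0)\|_2\le C(\Delta\kappa)^2\sqrt J\to0$. At $*$ we have $r_u=1+u_4g_4(0)$ exactly. This proves the first limit.

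Next, $\|g_j(u)\|_4^4$ is $O(1/N)$ for $j=1,2$, $O(1/J)$ for $j=3$ and $O(1/n)$ for $j=4$. This proves the second limit.

Finally, $\|(r_u-1)g_j(u)\|_2\le\|r_u-1\|_4\|g_j(u)\|_4\to0$. For $j=1,2,3,4$, the norm $\|g_j(u)-g_j(0)\|_2$ is respectively $0$, $O(N^{-1/2})$, $O(|\Delta\nu|+|\Delta\kappa|)$ and $O(|\Delta\tau|)$. It tends to zero when $j\in\cR$.
\end{proof}

Let $t_i$ be the eigenvalues of $T_u$, and put $\cD(u)^2=\sum_i\min(1,\log^2t_i)$. A Gaussian integral gives
\begin{equation}\label{aff}
\E_{\theta_0}Z(u)^{1/2}=\prod_i\{\cosh(\tfrac12\log t_i)\}^{-1/2}\le e^{-c\cD(u)^2}.
\end{equation}

\begin{lemma}[Separation]\label{sep}
There is a constant $\eta>0$ such that $\cD(u)^2\ge c|u|^2$ for near $\theta$ and $\cD(u)^2\ge cn^\eta$ for far $\theta$.
\end{lemma}

\begin{proof}
For $0\ne a\in E_\rho$ and $\theta\in\Theta'$, let $\pi_\theta$ be the probability measure on $\R^d$ with density proportional to $|\hat a|^2f_\theta$. Lemma~\ref{band} gives $\int(\kappa+|\omega|^2)^sd\pi_\theta\asymp\rho^{2s}$ for $s=-1$ and $s=\nu_-/2$. Applying Jensen's inequality with both exponents, we obtain
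\begin{equation}\label{mom}
\int\log(\kappa+|\omega|^2)\,d\pi_\theta=2\log\rho+O(1),\qquad \int\frac{d\pi_\theta}{\kappa+|\omega|^2}\asymp\rho^{-2}.
\end{equation}
In the noisy model the same lemma bounds the noise-to-signal ratio:
\begin{equation}\label{nsr}
\tau|a|^2\Big/\int|\hat a|^2f_\theta\,d\omega\le C\rho^{2\nu+d}\delta^d=C(\rho/\Omega_\theta)^{2\nu+d}.
\end{equation}

Put $R(a)=\log\{q_\theta(a)/q_{\theta_0}(a)\}$ and $x_\rho=\min\{1,\min_{0\ne a\in E_\rho}|R(a)|\}$. If $x_\rho>0$, then $R$ has constant sign on the projective space of $E_\rho$, which is connected. By the Courant--Fischer principle, at least $\dim E_\rho$ eigenvalues then satisfy $|\log t_i|\ge x_\rho$.

{\it Far parameters.} Let $\eta=d/(8m_+)$ and $\rho\in\{\delta^{-\eta},\delta^{-2\eta}\}$. The ratio \eqref{nsr} is $O(\delta^{d/2})$ on $\Theta'$. Differentiating $\log\int|\hat a|^2f_\theta\,d\omega$ along the segment from $\theta_0$ to $\theta$ and using \eqref{mom}, we find
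\[
R(a)=\Delta\varphi-2\Delta\nu\log\rho+O(|\Delta\nu|)+o(1),\qquad 0\ne a\in E_\rho .
\]
For one of the two values of $\rho$, $|\Delta\varphi-2\Delta\nu\log\rho|\ge\eta|\Delta\nu|\log(1/\delta)>\eta$. For this value $x_\rho\ge\eta/2$, so $\cD(u)^2\ge cV\delta^{-\eta d}\ge cn^\eta$.

{\it Near parameters.} Let $\cP=\{\Omega,\Omega/2,\Omega/4,\dots\}\cap[\rho_0,\infty)$. A sum of distinct terms $V\rho^d$, $\rho\in\cP$, is at most twice its largest term. Hence, for $0<x<1$,
\[
\sum_{\rho\in\cP:\,x_\rho>x}V\rho^d\le C\,\#\{i:|\log t_i|>x\}.
\]
Integration against $2x\,dx$ gives $\sum_{\rho\in\cP}V\rho^dx_\rho^2\le C\cD(u)^2$.

Let $\theta_t=\theta_0+t(\theta-\theta_0)$ and $\lambda_t=\int|\hat a|^2f_{\theta_t}\,d\omega/q_{\theta_t}(a)$. For $\rho\in\cP$, \eqref{near} and \eqref{nsr} give $c\le\lambda_t\le1$. Differentiation along the segment yields
\[
R(a)=\int_0^1\lambda_t\int\Bigl\{\Delta\varphi-\Delta\nu\log(\kappa_t+|\omega|^2)-\Delta\kappa\,\frac{\nu_t+d/2}{\kappa_t+|\omega|^2}\Bigr\}d\pi_{\theta_t}\,dt+O(|\Delta\tau|).
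\]
Choose $a\in E_\rho$ to minimize $|R|$, divide by $\int_0^1\lambda_t\,dt$, and apply \eqref{mom}. We obtain numbers $|b_\rho|\le C_1$ and $b'_\rho\in[1/C_1,C_1]$, with a constant $C_1$, such that
\[
F_\rho=A+\Delta\nu\{2\log(\Omega/\rho)+b_\rho\}-b_\rho'\,\Delta\kappa\,\rho^{-2},\qquad A=u_1/\sqrt N,
\]
satisfies $\min(1,|F_\rho|)\le C(x_\rho+|\Delta\tau|)$. Consequently,
\begin{equation}\label{sum}
\sum_{\rho\in\cP}V\rho^d\min(1,F_\rho^2)\le C\cE^2,\qquad \cE^2=\cD(u)^2+(N/n)u_4^2 .
\end{equation}

We first bound $u_1$ and $u_2$. Take $\rho=\Omega/M$ with $M\in\{1,M_1,M_2\}$, where $M_1<M_2$ are fixed powers of two and $2\log M_1\ge2C_1+1$. The three values $F_\rho$ are the image of $(A,\Delta\nu,\Delta\kappa/\Omega^2)$ under the matrix with rows $(1,\,2\log M+b_\rho,\,-b_\rho'M^2)$. Expansion along the last column shows that its determinant has absolute value at least
\[
M_2^2/C_1-4C_1M_1^2(\log M_2+C_1).
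\]
We fix $M_2$ so that this exceeds one. The inverse matrix is then bounded, so $|A|+|\Delta\nu|\le C\sum|F_\rho|$, where the sum is over the three values. The left side is bounded by \eqref{near}, so $|F_\rho|$ may be replaced by $\min(1,|F_\rho|)$. Now \eqref{sum} gives $|u_1|+|u_2|\le C\cE$.

Next, since $|\Delta\kappa|\rho^{-2}$ is bounded, every $\rho\in\cP$ satisfies
\[
|\Delta\kappa|\rho^{-2}\le C\bigl[\min(1,|F_\rho|)+|A|+|\Delta\nu|\{1+\log(\Omega/\rho)\}\bigr].
\]
Square this inequality, multiply by $V\rho^d$ and sum over $\cP$. We have $\sum_\cP V\rho^{d-4}\asymp J$ and $\sum_\cP V\rho^d\{1+\log(\Omega/\rho)\}^2\le CN$. Thus $|u_3|\le C\cE$. In the exact model $u_4=0$, and the proof is complete.

In the noisy model, $r_u-\tau/\tau_0$ vanishes at $*$, and $\Lambda_{\theta_0}(\R^d)\le CN$. By \eqref{ber} and Lemma~\ref{symb}(ii),
\[
\|T_u-(\tau/\tau_0)\Id\|_2\le C(|u_1|+|u_2|+|u_3|+\sqrt N|\Delta\tau|)\le C\cE .
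\]
The function $t\mapsto\min(1,|\log t|)$ is Lipschitz on $(0,\infty)$. Therefore
\[
\sqrt{n-k}\,\min\{1,|\log(\tau/\tau_0)|\}\le\cD(u)+C\cE,
\]
which gives $|u_4|\le C\cE$. Altogether $|u|^2\le C\cD(u)^2+C(N/n)u_4^2$. The last term can be absorbed on the left because $N/n\to0$.
\end{proof}

\begin{lemma}[Local expansion]\label{lan}
The eigenvalues of $\Gamma_n$ lie in $[c,C]$, and $W_n=\dot\ell(0)_\cR$ satisfies $\Gamma_n^{-1/2}W_n\to\cN(0,\Id)$ under $\theta_0$. For every bounded deterministic sequence $u\in\cU$,
\begin{gather}
\log Z(u)=\log Z(u^\circ)+u_\cR^\top W_n-\tfrac12u_\cR^\top\Gamma_nu_\cR+o_p(1),\label{exp}\\
D_n^{-\top}\cI_n(\theta)D_n^{-1}-\Gamma_n\to0 .\label{cont}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{ber} and Lemma~\ref{symb}, $\|G_j\|_2\le C$ and $\|G_j\|_{\op}\le\|G_j\|_4\to0$ for $j\in\cR$. For fixed $n$ and $u$ supported on $\cR$, we have $\cD(tu)^2/t^2\to2u_\cR^\top\Gamma_nu_\cR$ as $t\to0$. Lemma~\ref{sep} thus gives the lower bound on the eigenvalues. By \eqref{lr}, any bounded linear combination of the coordinates of $W_n$ is a weighted sum of independent centered $\chi_1^2$ variables, and the largest weight tends to zero. Lyapunov's theorem and the Cram\'er--Wold device give the normal limit.

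Write $T^\circ=T_{u^\circ}$. If $J\to\infty$, then $T^\circ=\Id$. Otherwise $d\le3$, $V$ is bounded, $c\le r_{u^\circ}\le C$ and $|r_{u^\circ}-1|\le C\jb\omega^{-2}1_{\R^d}$. In both cases \eqref{ber} and Lemma~\ref{lev}(i) give
\[
c\,\Id\le T^\circ\le C\,\Id,\qquad \|T^\circ-\Id\|_2\le\|T^\circ-\Id\|_{7/4}\le C .
\]
Put $H=T_u-T^\circ$ and $G=\sum_{j\in\cR}u_jG_j$. Lemma~\ref{symb}(iii) gives $\|H-G\|_2\to0$, so $\|H\|_{\op}\to0$. Thus $T_u^{-1}$, $(T^\circ)^{-1}$ and $(T^\circ)^{-1/2}$ are all at bounded Hilbert--Schmidt distance from $\Id$. It follows that
\[
M=(T^\circ)^{-1}-T_u^{-1}=(T^\circ)^{-1}HT_u^{-1},\qquad \tilde H=(T^\circ)^{-1/2}H(T^\circ)^{-1/2}
\]
differ from $H$ by $O(\|H\|_{\op})$ in Hilbert--Schmidt norm. Hence $\|M-G\|_2+\|\tilde H-G\|_2\to0$.

Let $h_i$ be the eigenvalues of $\tilde H$. Since $\tr(T^\circ M)=\sum_ih_i/(1+h_i)$, \eqref{lr} gives
\[
2\log\frac{Z(u)}{Z(u^\circ)}=(\zeta^\top M\zeta-\tr M)-\tr\{(T^\circ-\Id)M\}+\sum_i\Bigl\{\frac{h_i}{1+h_i}-\log(1+h_i)\Bigr\}.
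\]
The first term is $2u_\cR^\top W_n+o_p(1)$. The second is at most $\|T^\circ-\Id\|_{7/4}\|M\|_{7/3}$ in absolute value, which tends to zero because $\|M\|_2$ is bounded and $\|M\|_{\op}\to0$. The third is $-\frac12\|\tilde H\|_2^2+o(1)=-u_\cR^\top\Gamma_nu_\cR+o(1)$. This proves \eqref{exp}.

Finally, $D_n^{-\top}\cI_n(\theta)D_n^{-1}$ has entries $\frac12\tr(B_jB_l)$, where $B_j=T_u^{-1}T[r_ug_j(u)]$. By Lemma~\ref{symb}(iii),
\[
\|B_j-G_j\|_2\le C\|r_ug_j(u)-g_j(0)\|_2+\|T_u^{-1}-\Id\|_2\|G_j\|_{\op}\to0 .
\]
This proves \eqref{cont}.
\end{proof}

\begin{lemma}[Random sites]\label{iid}
If the $S_i/L$ are i.i.d.\ with a fixed bounded density on the unit cube, then the smallest admissible constant in Assumption~\ref{a2} at sample size $n$ is $O_p(1)$.
\end{lemma}

\begin{proof}
Let $M(r)$ be the number of ordered pairs of sites at distance at most $Lr$. We must show that $\sup_rM(r)/(n^2r^d)=O_p(1)$. Since $M$ is monotone and $M\le n^2$, it suffices to consider $r_j=2^jn^{-2/d}\le2$, $j\in\mathbb Z$. We have $\E M(r)\le Cn^2r^d$ and $\operatorname{Var}M(r)\le C(n^2r^d+n^3r^{2d})$.

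For large $t$, the event $\{M(r_j)>t2^{jd}\}$ has probability at most $Ct^{-2}(2^{-jd}+n^{-1})$ when $j\ge0$, by Chebyshev's inequality. There are $O(\log n)$ such indices. When $j<0$, Markov's inequality and the integrality of $M$ give the bound $C\min(2^{jd},1/t)$. The sum over $j$ tends to zero as $t\to\infty$, uniformly in $n$.
\end{proof}

\section{Proofs of main theorems}

\begin{proof}[Proof of Theorem~\ref{main}]
The bounds on $\Gamma_n$ are part of Lemma~\ref{lan}. Put $h=Z^{3/20}$, and let $B$ be a ball of radius $r_0$ centered in $\cU$. The dimension of $B$ is at most four, so Morrey's inequality bounds the H\"older norm of order $1/5$, which includes the supremum norm:
\begin{equation}\label{morrey}
\|h\|_{C^{1/5}(B)}^5\le C\int_B(h^5+|\nabla h|^5)\,du\le C\int_BZ(u)^{3/4}\{1+|\dot\ell(u)|^5\}\,du .
\end{equation}
By Cauchy--Schwarz and a change of measure,
\[
\E_{\theta_0}\bigl[Z(u)^{3/4}\{1+|\dot\ell(u)|^5\}\bigr]\le\{\E_{\theta_0}Z(u)^{1/2}\}^{1/2}\,\bigl[\E_\theta\{1+|\dot\ell(u)|^5\}^2\bigr]^{1/2}.
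\]
Under $\theta$, $\dot\ell_j(u)$ is a centered quadratic form in a standard Gaussian vector, with matrix $\frac12T_\theta[g_j(u)]$. Its tenth moment is therefore at most $C\|T_\theta[g_j(u)]\|_2^{10}$. By \eqref{ber}, Lemma~\ref{symb}(i), \eqref{aff} and Lemma~\ref{sep}, the last display is at most $Ce^{-c|u|^2}$ for near $\theta$ and at most $Cn^5e^{-cn^\eta}$ for far $\theta$.

Put $\hat u=u(\hat\theta)$, so that $h(\hat u)\ge h(0)=1$. Cover $\{u\in\cU:|u|\ge R\}$ by balls of radius $r_0$ that are centered in this set and have bounded overlap. Markov's inequality and \eqref{morrey} give
\[
\PP_{\theta_0}(|\hat u|\ge R)\le C\int_{|u|\ge R-r_0}e^{-c|u|^2}du+Cn^9e^{-cn^\eta}.
\]
This proves \eqref{tail}. Since $|\hat u|\le Cn$, every moment of $\hat u$ is bounded.

Now define
\[
\tilde h(u)=h(u^\circ)\exp\{\tfrac3{20}(u_\cR^\top W_n-\tfrac12u_\cR^\top\Gamma_nu_\cR)\}.
\]
By \eqref{morrey}, both $h$ and $\tilde h$ are stochastically bounded and equicontinuous on $\{u\in\cU:|u|\le R\}$, for each fixed $R$. Applying \eqref{exp} on finite nets shows that $\sup|h-\tilde h|=o_p(1)$ on this set.

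Let $u^*$ have coordinates $\Gamma_n^{-1}W_n$ in $\cR$ and agree with $\hat u$ otherwise. Then $u^*=O_p(1)$, and $u^*\in\cU$ with probability tending to one by Assumption~\ref{a4}. On that event $h(\hat u)\ge\max\{1,h(u^*)\}$. Therefore
\[
\exp\{\tfrac3{40}(\hat u-u^*)_\cR^\top\Gamma_n(\hat u-u^*)_\cR\}=\frac{\tilde h(u^*)}{\tilde h(\hat u)}\le1+o_p(1),
\]
and hence $\hat u_\cR=\Gamma_n^{-1}W_n+o_p(1)$. By Lemma~\ref{lan}, $\Gamma_n^{1/2}\hat u_\cR\to\cN(0,\Id)$. The left side of \eqref{clt} is the image of this vector under the deterministic orthogonal matrix $\cI_n(\theta_0)^{1/2}D_n^{-1}\Gamma_n^{-1/2}$, so it has the same limit. The moments converge by uniform integrability. Since \eqref{cont} holds along every bounded sequence, it holds uniformly on bounded sets, and it may be evaluated at $\hat u$. This gives the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{rates}]
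By Theorem~\ref{main}, $\E\hat u_\cR\hat u_\cR^\top=\Gamma_n^{-1}+o(1)$, and the eigenvalues of this matrix are bounded above and away from zero. The mean squared errors follow from \eqref{local}, because $\Delta\varphi=N^{-1/2}(u_1+2u_2\log\Omega)$ and $\log\Omega\asymp\log(1/\delta)$.

For the nugget, $G_4=(\Id-T[1_{\R^d}])/(\sqrt n\,\tau_0)$ and $\|T[1_{\R^d}]\|_2^2\le CN=o(n)$. Hence $2\tau_0^2(\Gamma_n)_{44}\to1$. For $j\le3$, \eqref{ber} and Cauchy--Schwarz give
\[
|\tr(G_4G_j)|\le\|G_4\|_{\op}\|g_j(0)\|_1\le C\sqrt{N/n}\to0 .
\]
Thus $(\Gamma_n^{-1})_{44}=2\tau_0^2+o(1)$, which gives the stated limit.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{eff}]
Put $e=\Gamma_n^{-1}D_n^{-\top}b_n/\sigma_n$. Then $e^\top\Gamma_ne=1$ and $|e|\le C$. Consider the submodel $u_\cR=te$, $u^\circ=0$, for $|t|\le R'=R/C$. In this submodel $b_n^\top(\theta-\theta_0)_\cR=t\sigma_n$, and by \eqref{cont} the Fisher information $I(t)$ tends to one uniformly. By the van Trees inequality with the squared-cosine prior (Gill and Levit, 1995), every estimator of $t$ has maximal mean squared error on $[-R',R']$ at least $\{\sup_tI(t)+\pi^2/R'^2\}^{-1}$. This proves the lower bound.

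For the upper bound, take any sequence $\theta_n\in\Theta$ with $|u(\theta_n)|\le R$. It satisfies Assumption~\ref{a4}, so Theorem~\ref{main} applies with true parameter $\theta_n$. The mean squared error of $b_n^\top\hat\theta_\cR$ is therefore $\{1+o(1)\}b_n^\top\cI_n(\theta_n)^{-1}b_n$. By \eqref{cont}, this equals $\{1+o(1)\}\sigma_n^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{explicit}]
Here $\kappa\notin\cR$, and the nugget is asymptotically orthogonal to the other coordinates by the proof of Corollary~\ref{rates}. It therefore suffices to show that $\frac12\tr(G_jG_l)\to\Gamma_{jl}$ for $j,l\in\{1,2\}$. Replacing $\cA$ by $\R^n$ changes $G_j$, padded with zeros, by a matrix of rank at most $2k$ whose operator norm tends to zero. We may thus assume $k=0$. Note that $N=\Omega^d$ and $n=\Omega^{2\nu_0+d}$.

We first restrict the frequencies. Fix $0<\epsilon<1/2$, and put $A=\{\xi:\epsilon\le|\xi|\le1/\epsilon\}$, $w_1=1$ and $w_2=w_{\theta_0}$. By Lemma~\ref{lev}, $\Lambda_{\theta_0}(\R^d\setminus\Omega A)\le CN\epsilon^\gamma$. Let $K$ be the covariance matrix of $Y$, and let $K_\epsilon$ be the same matrix with $f_{\theta_0}$ replaced by $f_{\theta_0}1_{\Omega A}$. Let $C_j$ be the matrix of the form $\int_{\Omega A}|\hat a|^2w_jf_{\theta_0}\,d\omega$. By \eqref{ber}, H\"older's inequality and Lemma~\ref{lev}(iii),
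\[
\tr(G_jG_l)=N^{-1}\tr(K^{-1}C_jK^{-1}C_l)+O(\epsilon^{\gamma/4}).
\]
Put $X_j=K_\epsilon^{-1/2}C_jK_\epsilon^{-1/2}$ and $Q=K_\epsilon^{1/2}K^{-1}K_\epsilon^{1/2}$. The trace on the right is $\tr(QX_jQX_l)$. We have $\|X_j\|_{\op}\le C\log(1/\epsilon)$, $0\le Q\le\Id$ and $\tr(\Id-Q)=\Lambda_{\theta_0}(\R^d\setminus\Omega A)$. Consequently,
\begin{equation}\label{cut}
\tr(G_jG_l)=N^{-1}\tr(X_jX_l)+O(\epsilon^{\gamma/4}).
\end{equation}

We compute the remaining trace by the classical commutator argument for Szeg\H{o}-type limits. Put $b_n(\xi)=\{nf_{\theta_0}(\Omega\xi)/\tau_0\}^{1/2}1_A(\xi)$, and define $F:\mathbb C^n\to L^2(\R^d)$ by $(Fa)(\xi)=(N/n)^{1/2}b_n(\xi)\hat a(\Omega\xi)$. We identify functions of $\xi$ with multiplication operators. With $c_{j,n}(\xi)=w_j(\Omega\xi)1_A(\xi)$, we have $K_\epsilon=\tau_0(\Id+F^*F)$ and $C_j=\tau_0F^*c_{j,n}F$. Hence
\[
\tr(X_jX_l)=\tr\{\psi(B)c_{j,n}\psi(B)c_{l,n}\},\qquad B=FF^*,\quad \psi(t)=t/(1+t).
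\]
The operator $B$ has kernel $Nb_n(\xi)\hat p_n(\Omega(\xi-\xi'))b_n(\xi')$. Uniformly in $\xi$, $c_{j,n}\to c_j=v(\xi)_j1_A$ and $b_n\to b$, where $b^2=e^{\varphi_0}|\xi|^{-2\nu_0-d}1_A/\tau_0$.

Let $\Pi$ be convolution with $N\hat p(\Omega\,\cdot)$. This is the Fourier multiplier with bounded nonnegative symbol $P(\cdot/\Omega)$, where $P=(2\pi)^dp$. For bounded real functions $g,g'$ with compact support and integers $s,s'\ge1$, Plancherel's identity gives
\begin{equation}\label{hs}
\langle g\Pi^s,g'\Pi^{s'}\rangle_{\mathrm{HS}}=\frac N{(2\pi)^d}\int gg'\,d\xi\int P^{s+s'}dx .
\end{equation}
By dominated convergence,
\begin{equation}\label{comm}
\|g\Pi-\Pi g\|_{\mathrm{HS}}^2=N\int|\hat p(\omega)|^2\int|g(\xi+\omega/\Omega)-g(\xi)|^2d\xi\,d\omega=o(N).
\end{equation}

Put $\bar B=b\Pi b$. This operator is nonnegative, its norm is bounded, and $\|\bar B\|_{\mathrm{HS}}^2=O(N)$. Condition \eqref{equi} gives $\|B-\bar B\|_{\mathrm{HS}}^2=o(N)$. The resolvent identity then gives $\|\psi(B)-\psi(\bar B)\|_{\mathrm{HS}}^2=o(N)$.

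By \eqref{comm}, both $\bar B^sg$ and $g\bar B^s$ differ from $gb^{2s}\Pi^s$ by $o(\sqrt N)$ in Hilbert--Schmidt norm. Thus \eqref{hs} implies that, for every polynomial $\phi$ with $\phi(0)=0$,
\[
N^{-1}\tr\{\phi(\bar B)c_j\phi(\bar B)c_l\}\to(2\pi)^{-d}\iint\phi\{P(x)b(\xi)^2\}^2c_j(\xi)c_l(\xi)\,d\xi\,dx .
\]
The limit extends to $\phi=\psi$, because $\psi(t)/t$ is a uniform limit of polynomials on bounded intervals of $[0,\infty)$ and $\|\bar B\|_{\mathrm{HS}}^2=O(N)$. Hence $N^{-1}\tr(X_jX_l)$ converges to twice the integral defining $\Gamma_{jl}$, restricted to $\xi\in A$. Letting $\epsilon\to0$ in \eqref{cut} completes the proof.
\end{proof}

\end{document}
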